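\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{subsection}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\EE{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cI{\mathcal{I}}
\def\cU{\mathcal{U}}
\def\eps{\varepsilon}
\def\tr{^{\mathsf T}}

\begin{document}

\title{Salem sets as attractors: explicit examples and typical non-conformal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\geq1$ and $0<s<d$, we write down a $C^\infty$ iterated function system on $\RR^d$ whose attractor is a Salem set of dimension $s$. We then study typical systems, whose maps need not be conformal. For almost every strongly separated $C^\infty$ system on $\RR^d$, in the sense of prevalence, we prove that the Hausdorff and box dimensions of the attractor are given by Falconer's singular value formula. Under the bunching condition $\|Df\|^2\|Df^{-1}\|<1$, we prove that almost every attractor is a Salem set. For $d\geq3$, the exponent $2$ in this condition cannot be increased.
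\end{abstract}

\section{Introduction}

\subsection{Basic Notation}

We write $e(x)=e^{2\pi ix}$ and $\widehat\mu(\xi)=\int e(\xi\cdot x)\,d\mu(x)$. The Euclidean norm is $|\cdot|$ and the operator norm is $\|\cdot\|$. Throughout, $X=[-1,1]^d$ and $o=(1,\dots,1)$.

Let $\cA$ be a finite alphabet with at least two letters, let $\Sigma=\cA^{\NN}$, and let $T$ be the shift on $\Sigma$. A word $u$ has length $|u|$, and $[u]$ is the set of sequences beginning with $u$. The first $j$ letters of $x$ form the word $x|j$.

We write $A\lesssim B$ if $A\leq CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. The constant may depend on parameters that have been fixed, but never on words, lengths, scales, or frequencies.

\subsection{Salem Sets and Fourier Dimension}

The Fourier dimension $\dim_F K$ of a compact set $K\subseteq\RR^d$ is the supremum of those $\beta\in[0,d]$ for which $K$ supports a probability measure with $|\widehat\mu(\xi)|\lesssim|\xi|^{-\beta/2}$. One always has $\dim_FK\leq\dim_HK$, and $K$ is a Salem set when equality holds.

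The first examples of fractional dimension, due to Salem \cite{salem} and Kahane \cite{kahane}, were random. Kaufman \cite{kaufman81} found explicit examples among the well-approximable numbers. Fraser and Hambrook carried his construction to $\QQ_p$ \cite{FH1} and to $\RR^d$ \cite{FH2}. Recently, Lai, Shi, and Xie \cite{LSX} found explicit Moran sets that are Salem.

All these constructions introduce new data at infinitely many scales. The basic examples of fractal geometry, by contrast, come from iterating a fixed finite collection of maps. This paper asks when such sets are Salem.

\subsection{Attractors: Explicit Examples}

By a \emph{system} we mean a tuple $f=(f_a)_{a\in\cA}$ of $C^\infty$ embeddings of $X$ into its interior, with $\|Df_a\|<1$ and with pairwise disjoint images. The systems form an open subset $\cI$ of $C^\infty(X,\RR^d)^{\cA}$. Put $f_u=f_{u_1}\circ\dots\circ f_{u_n}$ and $\pi_f(x)=\lim_n f_{x|n}(o)$. The attractor of $f$ is the Cantor set $K_f=\pi_f(\Sigma)$.

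Non-linear attractors often have positive Fourier dimension. This was shown for continued fractions by Kaufman \cite{kaufman80} and Jordan and Sahlsten \cite{JS}, for Fuchsian limit sets by Bourgain and Dyatlov \cite{BD}, and for general classes on the line in \cite{ARW}, \cite{BB}, \cite{BS}. Some non-conformal cases are treated in \cite{BKS}, \cite{leclerc}. See \cite{sahlsten} for a survey. The exponents in these results fall well short of the Salem exponent. Baker and Banaji \cite[Section 5]{BB} ask whether non-linear analytic attractors are Salem, and Banaji and Yu \cite{BY} remark that no attractor of non-integer dimension had been shown to be Salem. The closest positive result is due to Ekstr\"om \cite{ekstrom}: a suitable random $C^1$ diffeomorphism carries a given subset of $\RR$ to a Salem set.

Our first main result gives explicit smooth examples of every dimension.

\begin{thm}\label{thm explicit}
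Let $d\geq1$ and $0<s<d$. The system $f$ of $2^d$ maps defined in Section \ref{construction} has a Salem attractor of dimension $s$. Moreover, $K_f$ supports an explicit probability measure $\mu$ such that, for every $\eps>0$,
$$
|\widehat\mu(\xi)|\lesssim|\xi|^{-s/2+\eps}\quad(|\xi|\geq1),\qquad \mu(B(x,r))\lesssim r^{s-\eps}\quad(0<r\leq1).
$$
\end{thm}

By the restriction theorem of Mockenhaupt \cite{mock} and Mitsis \cite{mitsis}, it follows that $\|\widehat g\|_{L^2(\mu)}\lesssim\|g\|_q$ for $1\leq q<1+s/(4d-3s)$.

\subsection{Attractors: The Non-Conformal Setting}

For $d\geq2$, a typical system is not conformal. Its pieces $f_u(X)$ can be long, thin, and bent, and even the Hausdorff dimension of $K_f$ is hard to find.

For a matrix $M$ with singular values $\alpha_1\geq\dots\geq\alpha_d>0$, define
$$
\varphi^\sigma(M)=\alpha_1\cdots\alpha_{k-1}\alpha_k^{\sigma-k+1}\qquad(k-1\leq\sigma\leq k,\ 1\leq k\leq d).
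$$
Put
$$
\Phi_f^\sigma(u)=\sup_{z\in X}\varphi^\sigma(Df_u(z)),\qquad P_f(\sigma)=\lim_{n\to\infty}\frac1n\ln\sum_{|u|=n}\Phi^\sigma_f(u).
$$
The function $P_f$ is continuous and strictly decreasing. Its zero $s(f)\in(0,d]$ is the \emph{singularity dimension}. The following bound is proved in \cite{FS1}.

\begin{thm}[Feng--Simon]\label{thm FS}
For every system $f$, the upper box dimension of $K_f$ is at most $s(f)$.
\end{thm}

Falconer \cite{falconer88} proved equality for almost every translation of an affine system with small linear parts. Feng and Simon \cite{FS2} proved it for non-linear families satisfying a transversality condition, which they verified for special classes such as dominated triangular systems. Li, Pan, Tong, and Xu \cite{LPTX} have recently obtained dimension formulas for surface repellers and non-linear planar systems. We obtain equality for almost every system in every dimension.

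To say what ``almost every'' means, fix a smooth function $\zeta$ that is $1$ on $[-2,2]^d$ and vanishes outside $[-3,3]^d$. Define
\begin{equation}\label{probe}
h_\omega(z)=\sum_{\nu\geq1}2^{-\nu^{3/2}}\sum_{q\in X\cap2^{-\nu}\ZZ^d}\zeta(2^\nu(z-q))\big(t_{\nu,q}+S_{\nu,q}(z-q)\big).
\end{equation}
Here the vectors $t_{\nu,q}$ and the $d\times d$ matrices $S_{\nu,q}$ are independent. The vectors share one smooth density supported in the unit ball, and so do the matrices. The series converges in $C^\infty$, uniformly in $\omega$. We say that \emph{almost every} system has a property if, for every $g\in C^\infty(X,\RR^d)^\cA$, the tuple $f^\omega=(g_a+h_\omega)_{a\in\cA}$ almost surely either has the property or lies outside $\cI$. This is prevalence in the sense of Hunt, Sauer, and Yorke \cite{HSY}. In particular, such a property holds on a $C^\infty$-dense set of systems.

Our second main result is

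\begin{thm}\label{thm dim}
For every $d\geq1$ and almost every system $f$, the Hausdorff and box dimensions of $K_f$ equal $s(f)$.
\end{thm}

Following Falconer \cite{falconer94}, we call $f$ \emph{bunched} if
\begin{equation}\label{bunching}
\|Df_a(z)\|^2\,\|Df_a(z)^{-1}\|<1\qquad\forall a\in\cA,\ z\in X.
\end{equation}
This is an open condition, and it allows the pieces $f_u(X)$ to be exponentially eccentric. One might expect frequencies normal to such pieces to spoil the Fourier decay. Our third main result says that typically they do not.

\begin{thm}\label{thm salem}
For every $d\geq1$ and almost every bunched system $f$, the attractor $K_f$ is a Salem set of dimension $s(f)$.
\end{thm}

The hypothesis is sharp in the following sense.

\begin{thm}\label{thm sharp}
Let $d\geq3$ and $\theta_0>2$. There is a non-empty open set of systems of two maps, all satisfying $\|Df_a\|^{\theta_0}\|Df_a^{-1}\|<1$, none of which has a Salem attractor.
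\end{thm}

\subsection{Problems for Future Study}

\begin{prob}
Find an explicit real-analytic system on the line with a Salem attractor. The systems in Theorem \ref{thm explicit} are not analytic, and our method says nothing about particular classical sets such as the badly approximable numbers.
\end{prob}

\begin{prob}
Determine $\dim_FK_f$ for almost every system that is not bunched. Is bunching needed in Theorem \ref{thm salem} when $d=2$?
\end{prob}

\begin{prob}
Prove versions of Theorems \ref{thm dim} and \ref{thm salem} for non-conformal systems with overlaps, and in $\QQ_p^d$.
\end{prob}

\subsection{Structure of the Paper}

Section \ref{prelim} collects facts about systems and about the perturbation \eqref{probe}. Section \ref{proof explicit}, which can be read independently, proves Theorem \ref{thm explicit}. Theorems \ref{thm dim}, \ref{thm salem}, and \ref{thm sharp} are proved in Sections \ref{proof dim}, \ref{proof salem}, and \ref{proof sharp}.

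\subsection{Remarks on the Proofs}

A perturbation of a system acts at every step of every orbit, so there is no obvious independence between scales. However, a perturbation localized near a piece $f_w(X)$ is felt only where the word $w$ occurs. In words of length $n$, most subwords of length $\sqrt n$ occur only once, and smoothness allows a perturbation of size $e^{-o(n)}$ on each corresponding piece. This recovers enough of the independence that is assumed in the random model of Jordan, Pollicott, and Simon \cite{JPS}. Perturbing along non-recurrent orbits to prove prevalence also appears in the work of Kaloshin and Hunt \cite{KH}. The use of high moments to get pointwise decay goes back to Salem and Kahane.

In Theorem \ref{thm explicit}, marker words play the same role. We use polynomial values modulo a prime as digits and expand in characters, as Lai, Shi, and Xie \cite{LSX} do; they trace this device to Korobov. We need cancellation that survives arbitrary phases on groups of letters, and we get it from a chain structure modelled on the Rudin--Shapiro polynomials \cite{rudin}. Our maps have constant derivative on the attractor, like the pseudo-affine systems of \cite{ABRS}.

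\section{Systems and Their Perturbations}\label{prelim}

\subsection{Basic Properties}

Every system has a neighbourhood on which, for some $0<\rho<\lambda<1$,
\begin{equation}\label{constants}
\|Df_a\|\leq\lambda,\qquad|f_a(z)-f_a(z')|\geq\rho|z-z'|,
\end{equation}
and the sets $\{o\}$ and $f_a(X)$, $a\in\cA$, are at mutual distance at least $\rho$. In the bunched case we may also assume that the left side of \eqref{bunching} is at most some $\vartheta<1$. The chain rule gives $\|D^2f_u\|\lesssim1$. We will often use
$$
\varphi^\sigma(MM')\leq\varphi^\sigma(M)\varphi^\sigma(M'),\qquad\varphi^\sigma(M)\leq\|M\|^{\sigma-\beta}\varphi^\beta(M)\quad(0\leq\beta\leq\sigma).
$$
The next two lemmas are versions of estimates in \cite{falconer88} and \cite{falconer94}.

\begin{lem}\label{integral}
Let $\beta\in(0,d)$ be a non-integer. For all invertible $M$ and all $b,v\in\RR^d$ with $v\neq0$,
$$
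\int_{\|S\|\leq1}|M(b+Sv)|^{-\beta}\,dS\lesssim|v|^{-\beta}/\varphi^\beta(M).
$$
\end{lem}
\begin{proof}
We may assume $|v|=1$. Then $Sv$ has a bounded density on the unit ball. So the set where $|M(b+Sv)|\leq r$ has measure $\lesssim\prod_i\min(1,r/\alpha_i)\leq r^k/\varphi^k(M)$ for each integer $0\leq k\leq d$. Integrate against $r^{-\beta-1}dr$, using $k=\lceil\beta\rceil$ for $r\leq\alpha_{\lceil\beta\rceil}$ and $k=\lfloor\beta\rfloor$ otherwise.
\end{proof}

\begin{lem}\label{distortion}
Let $f$ be bunched and let $r\geq0$. The matrix functions $Df_u(o)^{-1}Df_u(\cdot)$ and their inverses are bounded in $C^r(X)$, uniformly in $u$ and locally uniformly in $f$.
\end{lem}
\begin{proof}
Fix $z\in X$ and put $G_u=f_u-f_u(z)$. Let $a_u\leq\lambda^{|u|}$ be the product of the norms of the factors in the chain rule for $Df_u(z)$. For a letter $b$, we have
$$
G_{bu}=Df_b(f_u(z))G_u+R\circ G_u,
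$$
where $R$ is the first-order Taylor remainder of $f_b$ at $f_u(z)$. If $\|G_u\|_{C^{r-1}}\lesssim1$, then
$$
\|R\circ G_u\|_{C^r}\lesssim\|G_u\|_{C^0}\|G_u\|_{C^r}+\|G_u\|_{C^{r-1}}^2,
$$
with the last term absent for $r=0$.

We claim $\|G_u\|_{C^r}\lesssim a_u$, and argue by induction on $r$. On passing from $u$ to $bu$, the ratio $\|G_u\|_{C^r}/a_u$ is multiplied by at most $1+O(\lambda^{|u|})$ and increased by $O(\lambda^{|u|})$. This proves the claim. Consequently
$$
\|Df_{bu}(z)^{-1}G_{bu}-Df_u(z)^{-1}G_u\|_{C^r}\lesssim\|Df_u(z)^{-1}\|a_u^2\leq\vartheta^{|u|}.
$$
Summing shows that $Df_u(z)^{-1}Df_u(\cdot)$ is bounded in every $C^r$. Since $z$ is arbitrary, the inverses are bounded in $C^0$, and hence in every $C^r$.
\end{proof}

\subsection{Reduction}\label{reduction}

We now localize Theorems \ref{thm dim} and \ref{thm salem}. Take $f_*\in\cI$ and a non-integer $\beta\in(0,s(f_*))$. Choose $\kappa>0$ with $\beta+\kappa<s(f_*)$, and choose $\rho,\lambda$ (and $\vartheta$, if $f_*$ is bunched) as above. Let $\delta>0$ be small in terms of $d,\#\cA,\beta,\kappa,\rho,\lambda,\vartheta$, and let $\eta>0$ be small in terms of these and $\delta$. Finally, choose $\sigma\in(\beta+\kappa,s(f_*))$ with $P_{f_*}(\sigma)<\eta$.

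For some $n$ we have $\sum_{|u|=n}\Phi^\sigma_{f_*}(u)<e^{\eta n}$. Hence, if $\cU$ is a small neighbourhood of $f_*$, the submultiplicative weight $\Phi(u)=\sup_{f\in\cU}\Phi_f^\sigma(u)$ satisfies
\begin{equation}\label{growth}
\sum_{|u|=n}\Phi(u)\lesssim e^{\eta n}\qquad\forall n\geq0.
\end{equation}
All parameters can be taken rational, and $\cU$ can be taken from a countable base. In view of Theorem \ref{thm FS}, it therefore suffices to fix these data and prove that, almost surely on the event
\begin{equation}\label{event}
f^\omega\in\cU,\qquad s(f^\omega)>\sigma,
\end{equation}
the attractor has Hausdorff dimension (in the bunched case, Fourier dimension) at least $\beta$.

Call $(t_{\nu,q},S_{\nu,q})$ a \emph{variable of level $\nu$}. If $f^\omega$ lies in an open set, then for some $\nu_0$ it remains there however the variables of level greater than $\nu_0$ are changed within the unit balls. By conditioning on the first $\nu_0$ levels, we may thus assume that $f^\omega\in\cU$ for all values of the remaining variables. We write $f=f^\omega$ from now on, except in Sections \ref{proof explicit} and \ref{proof sharp}.

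\subsection{Windows}\label{windows}

Let $n$ be large and $\ell=\lceil\sqrt n\,\rceil$. The \emph{window} of $x\in\cA^n$ at position $j$, where $0\leq j\leq n-\ell$, is $x_{j+1}\cdots x_{j+\ell}$. The position is \emph{repeated} if $x$ has the same window at another position. The word $x$ is \emph{$\delta$-simple} if it has at most $\delta n$ repeated positions.

\begin{lem}\label{repeats}
The sum of $\Phi(x)$ over all $x\in\cA^n$ that are not $\delta$-simple tends to zero exponentially in $n$.
\end{lem}
\begin{proof}
In such a word, either $\delta n/2$ windows have an earlier copy or $\delta n/2$ windows have a later copy. The cases are symmetric, so consider the first. Select at least $\delta n/(2\ell)$ disjoint windows of this kind. There are $n^{O(n/\ell)}=e^{o(n)}$ choices for their positions and the positions of their copies.

Given these choices, $x$ is determined by the at most $n/\ell+1$ segments outside the selected windows. Each selected window has weight at most $\lambda^{\beta\ell}$. By submultiplicativity and \eqref{growth}, the sum is at most $e^{\eta n+o(n)}\lambda^{\beta\delta n/2}$, and $\eta$ is small in terms of $\delta$.
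\end{proof}

The \emph{orbit} of $x\in\cA^n$ consists of the points $z_j(x)=f_{x_{j+1}\cdots x_n}(o)$, $0\leq j\leq n$. Let $\nu$ be the least integer with $10d\,2^{-\nu}<\rho^\ell$, and put
$$
\eps_n=2^{-\nu^{3/2}}=e^{-O(n^{3/4})}.
$$
Whenever we estimate an expectation involving words of length $n$, we first condition on all variables of level other than $\nu$.

\begin{lem}\label{private}
Let $x\in\cA^n$ and $1\leq j\leq n-\ell$. There is a $q\in X\cap2^{-\nu}\ZZ^d$ such that the following holds for all values of the variables of level $\nu$. The function $\zeta(2^\nu(\cdot-q))$ equals $1$ near $z_j(x)$. For any $x'\in\cA^n$, it vanishes near $z_{j'}(x')$ unless $x'$ has the same window at $j'$ as $x$ has at $j$.
\end{lem}
\begin{proof}
Because the maps contract, changing the variables of level $\nu$ moves $z_j(x)$ by $O(\eps_n)=o(2^{-\nu})$. Take a grid point nearest to its location when these variables vanish. This gives the first assertion.

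If the suffixes defining $z_j(x)$ and $z_{j'}(x')$ have a longest common prefix $w$ with $|w|<\ell$, then these points are the images under $f_w$ of points at distance at least $\rho$. They are therefore at least $\rho^\ell$ apart, which gives the second assertion.
\end{proof}

We call $(t,S)=(t_{\nu,q},S_{\nu,q})$ the \emph{variable attached to $(x,j)$}. It has no effect on the orbit, or the derivatives along the orbit, of a word not containing this window.

Suppose $j$ is not repeated in $x$, and write $x=vaw$ with $a\in\cA$ and $|va|=j$. Let only $(t,S)$ vary. Then $z=f_w(o)$ and $Df_w(o)$ stay fixed, while
\begin{equation}\label{local}
f_a(z)=b+\eps_nt',\qquad Df_a(z)=B+\eps_nS,\qquad t'=t+S(z-q),
\end{equation}
with $b$ and $B$ fixed. Near $f_a(z)$, the map $f_v$ agrees with the corresponding map of the system in which $(t,S)=0$. The same is true for every suffix of $v$. The pair $(t',S)$ has a bounded density with bounded support, so we can apply Lemma \ref{integral} in $S$ with $t'$ held fixed.

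\section{Proof of Theorem \ref{thm explicit}}\label{proof explicit}

\subsection{Construction}\label{construction}

In this section, $|\cdot|$ is the maximum norm on $\RR^d$. Let $\cA=\{-1,1\}^d$, $D=2^d$, and $\rho=D^{-1/s}<1/2$. Order $\cA$ lexicographically and call its first two letters $\mathtt0$ and $\mathtt1$.

An \emph{$i$-group} is a word of length $i^2$ with the letter $\mathtt1$ in places $i,2i,\dots,i^2$. There are $G_i=D^{i(i-1)}$ of them, and we identify them with $1,\dots,G_i$ in lexicographic order. Let $W_i$ consist of the words
$$
w=\mathtt0^i\mathtt1\,y_1\;\mathtt0^i\mathtt1\,y_2\;\cdots\;\mathtt0^i\mathtt1\,y_i,
$$
where $y_1,\dots,y_i$ are $i$-groups. Their length is $\ell_i=i(i^2+i+1)$. The displayed copies of $\mathtt0^i\mathtt1$ are called \emph{separators}.

Let $p_i$ be the least prime greater than $G_i$, so that $p_i\leq2G_i$, and let $J_i=\lceil i^{5/2}\rceil$. For $w\in W_i$, define $Q_k(w)\in\{0,\dots,p_i-1\}$ and $\psi(w)\in[0,1]^d$ by
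$$
Q_k(w)\equiv\sum_{r=1}^{i-1}(y_ry_{r+1})^k\pmod{p_i},\qquad\psi(w)_c=\sum_{k=1}^{J_i}p_i^{-k}Q_{(c-1)J_i+k}(w)\quad(1\leq c\leq d).
$$
Fix $i_0$ sufficiently large in terms of $s$ and $d$. For $x\in\Sigma$, put
\begin{equation}\label{coding}
\Psi(x)=\sum_{i\geq i_0}\rho^{i^{7/2}}\sum_{w\in W_i}\psi(w)\mathbf1_{[w]}(x),\qquad\pi(x)=\sum_{j\geq1}\rho^{j-1}\Big(\frac{x_j}2+\Psi(T^jx)\Big).
\end{equation}

Suppose $x$ and $y$ have exactly $n$ initial letters in common. Without the terms involving $\Psi$, the distance $|\pi(x)-\pi(y)|$ would lie between $(1-2\rho)\rho^n$ and $2\rho^n$. The words of $W_i$ contribute to the difference only for $j>n-\ell_i$, so these terms change it by at most $4\rho^n\sum_{i\geq i_0}\rho^{i^{7/2}-\ell_i}$. Thus, with $c_0=1/2-\rho$,
\begin{equation}\label{bilip}
c_0\rho^n\leq|\pi(x)-\pi(y)|\leq3\rho^n.
\end{equation}

For $w\in W_i$, let $\zeta_w$ be the indicator of the $(c_0\rho^{\ell_i}/3)$-neighbourhood of $\pi([w])$, convolved with the standard mollifier of radius $c_0\rho^{\ell_i}/9$. It equals $1$ near $\pi([w])$ and $0$ near the rest of $\pi(\Sigma)$. For fixed $i$ these functions have disjoint supports and $C^r$ norm $\lesssim\rho^{-r\ell_i}$. Define
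$$
f_a(z)=\rho z+\frac a2+\sum_{i\geq i_0}\rho^{i^{7/2}}\sum_{w\in W_i}\psi(w)\zeta_w(z)\qquad(a\in\cA).
$$
The series converges in $C^\infty$ and is small in $C^1$, so $f$ is a system. By \eqref{coding}, $f_a(\pi(x))=\pi(ax)$. Hence $K_f=\pi(\Sigma)$, and \eqref{bilip} gives $\dim_HK_f=s$.

\subsection{The Measure}

Let $x=\mathtt1w_{i_0}w_{i_0+1}\cdots$, where the $w_i\in W_i$ are independent and uniformly distributed, and let $\mu$ be the law of $\pi(x)$. The non-random letters of $x$ have density zero. So \eqref{bilip} gives $\mu(B(z,r))\lesssim r^{s-\eps}$.

Let $n_i\sim i^4/4$ be the number of letters before $w_i$. The Fourier decay follows from two lemmas.

\begin{lem}\label{markers}
The difference $\pi(x)-\sum_i\rho^{n_i-1+i^{7/2}}\psi(w_i)$ is an absolutely convergent sum of terms each depending on at most one of the groups of $x$.
\end{lem}

\begin{lem}\label{chain}
Let $a_1,\dots,a_i$ be functions of modulus one on the $i$-groups, and let $\tau\in\RR^d$ with $0<|\tau|\leq p_i^{J_i}/2$. Uniformly in these data, as $i\to\infty$,
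$$
\big|\EE_{w\in W_i}\,a_1(y_1)\cdots a_i(y_i)\,e(\tau\cdot\psi(w))\big|\leq|\tau|^{-1}+D^{-(1/2-o(1))\ell_i}.
$$
\end{lem}

Write $|\xi|=\rho^{-n}$, with $n$ large. By Lemma \ref{markers} and independence, $|\widehat\mu(\xi)|$ is a product over $i$ of expressions as in Lemma \ref{chain}, with $\tau=\rho^{n_i-1+i^{7/2}}\xi$. For a large constant $C$, consider those $i$ with
$$
i\geq Cn^{2/9},\qquad n_i+2i^{7/2}\leq n.
$$
For them, $\rho^{-i^{7/2}}\leq|\tau|\leq p_i^{J_i}/2$, so the $i$th factor is at most $D^{-(1/2-o(1))\ell_i}$. Their lengths $\ell_i$ sum to $n-O(n^{8/9})$. All other factors are at most $1$. Therefore $|\widehat\mu(\xi)|\leq D^{-n/2+o(n)}=|\xi|^{-s/2+o(1)}$, which proves Theorem \ref{thm explicit}.

\subsection{Proof of Lemma \ref{markers}}

\begin{proof}
The terms $x_j/2$ in \eqref{coding} have the required form. The others come from occurrences in $x$ of words of $W_k$, $k\geq i_0$. Such a word begins with $\mathtt0^k$ and does not contain $\mathtt0^{k+1}$. Consider an interval of $\ell_k$ places starting in $w_i$.

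If $i<k$, it cannot carry a word of $W_k$, because runs of $\mathtt0$ starting in $w_i$ are too short. If $i=k$, an occurrence must start at a separator. This must be the first separator of $w_k$, since otherwise the interval contains the run $\mathtt0^{k+1}$ that opens $w_{k+1}$. This occurrence gives the term $\rho^{n_k-1+k^{7/2}}\psi(w_k)$.

Finally, let $i>k$. If the interval meets two groups, it contains a separator, hence $\mathtt0^{k+1}$, and it contributes nothing. Otherwise its contribution depends on at most one group.
\end{proof}

\subsection{Proof of Lemma \ref{chain}}

\begin{proof}
Write $p=p_i$, $J=J_i$, $G=G_i$. Expand each function $u\mapsto e(\tau_cp^{-k}u)$ on $\{0,\dots,p-1\}$ in the additive characters of $\FF_p$. By summing geometric series, its coefficients have $\ell^1$ norm at most $C\ln p$. Multiplying these $dJ$ expansions gives
$$
e(\tau\cdot\psi(w))=\sum_Pc_P\prod_{r=1}^{i-1}e\big(P(y_ry_{r+1})/p\big),\qquad\sum_P|c_P|\leq(C\ln p)^{dJ}=e^{o(i^3)}.
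$$
Here $P$ runs over the polynomials over $\FF_p$ of degree at most $dJ<p$ with $P(0)=0$. The zero polynomial has
$$
|c_P|=\prod_{c=1}^d\Big|p^{-J}\sum_{0\leq u<p^J}e(\tau_cu/p^J)\Big|\leq|\tau|^{-1}.
$$
For $P\neq0$, the singular values of the matrix $(e(P(yy')/p))_{y,y'\in\FF_p^\times}$ are the numbers $|\sum_{z\neq0}\chi(z)e(P(z)/p)|$, where $\chi$ runs over the multiplicative characters. Weil's bound \cite{weil} says that these are at most $(\deg P)\sqrt p$. So the submatrix $M$ indexed by $1,\dots,G$ has norm at most $dJ\sqrt p$.

Let $A_r$ be the diagonal unitary matrix with entries $a_r(y)$. The average corresponding to $P$ is
$$
G^{-i}\,\mathbf1\tr A_1MA_2M\cdots MA_i\mathbf1.
$$
Its modulus is at most $(dJ\sqrt p/G)^{i-1}=D^{-(1/2-o(1))i^3}$. Since $\ell_i\sim i^3$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm dim}}\label{proof dim}

\subsection{Reduction}

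We work in the setting of Section \ref{reduction}. Fix an integer $C_0$ with $\lambda^{C_0}\leq\rho^2$. The theorem follows from the next lemma.

\begin{lem}\label{pair}
Let $n$ be large and $N=C_0n$. Let $x,y\in\cA^N$ be $\delta$-simple words whose longest common prefix $u$ has length $n$. Then
$$
\EE\big[\Phi_f^\sigma(u)\,|f_x(o)-f_y(o)|^{-\beta}\big]\leq e^{C\delta n}\lambda^{\kappa n},
$$
where $C$ depends only on $d,\rho,\lambda$.
\end{lem}

\begin{proof}[Proof that Lemma \ref{pair} implies Theorem \ref{thm dim}]
Suppose \eqref{event} holds. Every finite cover of $\Sigma$ by cylinders $[u]$ has $\sum\Phi_f^\sigma(u)\geq1$. Otherwise, parsing long words into words of the cover and a bounded remainder would give $P_f(\sigma)\leq0$. By the max-flow min-cut theorem for trees, there is a probability measure $m$ on $\Sigma$ with $m([u])\leq\Phi_f^\sigma(u)$ for all $u$. By Lemma \ref{repeats} and Borel--Cantelli, we can restrict $m$ to a set of positive measure on which all prefixes beyond some fixed length are $\delta$-simple.

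Consider the $\beta$-energy of $\pi_fm$. Two sequences with exactly $n$ common initial letters have images at least $\rho^{n+1}$ apart. Truncating them to length $N=C_0n$ moves the images by $O(\rho^{2n})$. So, for large $n$, such pairs contribute at most a constant times
$$
E_n=\sum\Phi(u)\Phi(v)\Phi(v')\cdot\Phi_f^\sigma(u)\,|f_{uv}(o)-f_{uv'}(o)|^{-\beta},
$$
where the sum is over the pairs $x=uv$, $y=uv'$ in Lemma \ref{pair}. Note that $E_n$ does not involve $m$. By \eqref{growth},
$$
\EE E_n\lesssim e^{2\eta N+C\delta n}\lambda^{\kappa n},
$$
which is summable. So the energy is almost surely finite, and $\dim_HK_f\geq\beta$.
\end{proof}

\subsection{Proof of Lemma \ref{pair}}

\begin{proof}
We use Section \ref{windows} for words of length $N$. Let $L=\lceil n^{7/8}\rceil$. Call $j\leq n-C_0L$ \emph{free} if it is repeated in neither $x$ nor $y$. At these positions the windows of $x$ and $y$ agree. Starting with $j_0=0$, let $j_i$ be the least free position that is at least $j_{i-1}+L$, and continue for as long as possible. We get disjoint intervals $(j_i-L,j_i]$, $1\leq i\leq k\leq n/L$, that cover all but $2\delta N+O(L)$ places of $u$. Let $b_i$ be the subword of $u$ on the $i$th interval. Put
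$$
M_i=Df_{b_i}(z_{j_i}(x)),\qquad\Delta_j=z_j(x)-z_j(y),\qquad R_i=\varphi^\sigma(M_i)\Big(\frac{|M_i\Delta_{j_i}|}{|\Delta_{j_i}|}\Big)^{-\beta}.
$$

The set $f_{u_{j_i+1}\cdots u_n}(X)$ has diameter $O(\rho^{2L})$. On its convex hull, $Df_{b_i}$ differs from $M_i$ by $O(\rho^{2L})$, whereas $\|M_i^{-1}\|\leq\rho^{-L}$. Hence
$$
\Phi_f^\sigma(u)\leq\prod_i2^d\varphi^\sigma(M_i),\qquad|\Delta_{j_i-L}|\geq\tfrac12|M_i\Delta_{j_i}|.
$$
We have $|\Delta_n|\geq\rho$, and $|\Delta_{j-1}|\geq\rho|\Delta_j|$ at the uncovered places. Therefore
$$
\Phi_f^\sigma(u)|\Delta_0|^{-\beta}\leq e^{O(\delta n)+o(n)}R_1\cdots R_k.
$$

The variable attached to $(x,j_i)$ is felt by the two orbits only at position $j_i$. So it does not affect $\Delta_{j_i}$ or $R_{i+1},\dots,R_k$. By \eqref{local}, $M_i=M(B+\eps_NS)$, where $\|M\|\leq\lambda^{L-1}$ and $M$ depends on this variable only through $t'$. Also $\varphi^\sigma(M_i)\leq\varphi^\sigma(M)\leq\lambda^{\kappa(L-1)}\varphi^\beta(M)$. By Lemma \ref{integral}, the average of $R_i$ over this variable is at most $C'\eps_N^{-\beta}\lambda^{\kappa L}$.

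Averaging in the order $i=1,\dots,k$ gives $\EE R_1\cdots R_k\leq(C'\eps_N^{-\beta})^k\lambda^{\kappa kL}$. The first factor is $e^{O(n^{7/8})}$, and $kL\geq n-2\delta N-O(L)$. This proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm salem}}\label{proof salem}

\subsection{Reduction}

We again work in the setting of Section \ref{reduction}, now with $\cU$ consisting of bunched systems. Let $L\geq1$. Call a probability vector $m$ on $\cA^L$ \emph{admissible} for $f$ if
\begin{equation}\label{admissible}
\sum_{u\in\cA^L}m(u)^2\,|Df_{vu}(o)\tr\xi|^{-\beta}\leq|Df_v(o)\tr\xi|^{-\beta}
\end{equation}
for all words $v$ and all $\xi\neq0$. Let $\cU_m$ be the interior of the set of systems in $\cU$ for which $m$ is admissible. There are countably many $m$ with rational entries, so the theorem follows from two lemmas.

\begin{lem}\label{directions}
Almost surely on the event \eqref{event}, $f\in\cU_m$ for some $L$ and some rational $m$ on $\cA^L$.
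\end{lem}

\begin{lem}\label{cancellation}
For every $m$, almost surely on the event $f\in\cU_m$, we have $\dim_FK_f\geq\beta$.
\end{lem}

The first lemma says that no frequency is nearly normal to too many pieces. The second gives square-root cancellation among the pieces.

\subsection{Proof of Lemma \ref{directions}}

\begin{proof}
For a nowhere vanishing Borel vector field $V$ on $X$, let
$$
Y_n(V)=\sum_{\substack{x\in\cA^n\\\delta\text{-simple}}}y(x),\qquad y(x)=\varphi^\sigma(Df_x(o))^2\,|Df_x(o)\tr V(f_x(o))|^{-\beta}.
$$

\emph{Step 1: a fixed field.} We show that there is a $\gamma<1$ such that, for every $k$, all $n$ large in terms of $k$, and every non-random $V$ with $|V|=1$,
\begin{equation}\label{Y moment}
\EE\,Y_n(V)^k\leq\gamma^{3kn}.
\end{equation}
Expand the power, fix the first $k-1$ words, and let $x$ be the last. Let $j\geq1$ be the first position of $x$ that is not repeated and whose window occurs in none of the other words. If there is none, put $j=n$. Write $x=vaw$ with $|va|=j$. Bunching gives
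\begin{equation}\label{single}
\varphi^\sigma(Df_u)^2\,\|Df_u^{-1}\|^\beta\leq\big(\|Df_u\|^2\|Df_u^{-1}\|\big)^\beta\leq\vartheta^{\beta|u|}
\end{equation}
for all words $u$, at every point. In particular $y(x)\leq\vartheta^{\beta n}$, which is the bound we use if $j=n$.

If $j<n$, average over the variable attached to $(x,j)$. This does not affect the other $k-1$ factors. With $t'$ fixed in \eqref{local}, the matrix $M=Df_v(f_a(z))$ and the vector $\tau=M\tr V(f_x(o))$ are fixed, and $|\tau|\geq\|M^{-1}\|^{-1}$. Moreover,
$$
y(x)\leq\varphi^\sigma(M)^2\varphi^\sigma(Df_w(o))^2\,\big|Df_w(o)\tr(B\tr\tau+\eps_nS\tr\tau)\big|^{-\beta}.
$$
By Lemma \ref{integral} and \eqref{single}, the average of $y(x)$ is
$$
\lesssim\eps_n^{-\beta}\,\vartheta^{\beta j}\,\lambda^{\kappa(n-j)}\Phi(w).
$$

Next we count the possible prefixes $x|j$. Read the prefix from the left. When the window at the current position occurs in another word, copy those $\ell$ letters. Otherwise, spell out one letter. At most $\delta n+\ell+1$ letters are spelled out, and there are at most $n/\ell$ copies, each described by its source and destination. So there are at most $(\#\cA)^{\delta n}e^{o(n)}$ prefixes. By \eqref{growth}, the sum of our bounds over all $x$ is at most
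$$
(\#\cA)^{\delta n}e^{o(n)}\sum_{j\leq n}\vartheta^{\beta j}(\lambda^\kappa e^\eta)^{n-j}.
$$
As $\delta$ and $\eta$ are small, this is at most $\gamma^{3n}$ for large $n$, with $\gamma<1$ independent of $k$. Induction on $k$ proves \eqref{Y moment}.

\emph{Step 2: all smooth fields.} Choose $r\geq1$ with $\gamma^{r/d}<\rho$. There are $e^{O(n)}$ polynomial vector fields $P$ of degree less than $r$ with coefficients in $\gamma^{rn/d}\ZZ\cap[-n,n]$. Let $P^*=P/|P|$, with a fixed unit value where $P=0$. By \eqref{Y moment} with $k$ large and Borel--Cantelli, almost surely $Y_n(P^*)\leq\gamma^{2n}$ for all these $P$ and all large $n$.

Let $\mathcal V_H$ be the set of fields with $\|V\|_{C^r}\leq H$ and $|V|\geq1/H$. Cover $X$ by $O(\gamma^{-n})$ cubes of side $\gamma^{n/d}$. For large $n$, Taylor's theorem shows that on each cube any $V\in\mathcal V_H$ is within $O(\gamma^{rn/d})=o(\rho^n)$ of one of the fields $P$. The singular values of $Df_x(o)$ lie in $[\rho^n,1]$, so $|Df_x(o)\tr V|\gtrsim|Df_x(o)\tr P^*|$ on that cube. Summing over the cubes, we find that almost surely, for every $H$,
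\begin{equation}\label{all fields}
\sup_{V\in\mathcal V_H}Y_n(V)=O(\gamma^n).
\end{equation}

\emph{Step 3: the weights.} Fix $f$ satisfying \eqref{event} and \eqref{all fields}. Since $P_f(\sigma)>0$, submultiplicativity gives $\sum_{|x|=n}\Phi_f^\sigma(x)\geq1$ for all $n$. By Lemmas \ref{distortion} and \ref{repeats}, the sum of $\varphi^\sigma(Df_x(o))$ over the $\delta$-simple $x\in\cA^n$ is $\gtrsim1$ for large $n$. Normalize these weights and approximate them by rationals. For any given $H$, we get an $L$ and a rational probability vector $m$ on $\cA^L$ such that
\begin{equation}\label{strict}
\sup_{V\in\mathcal V_H}\sum_um(u)^2\,|Df_u(o)\tr V(f_u(o))|^{-\beta}<1.
\end{equation}
Since $\mathcal V_H$ is equicontinuous, \eqref{strict} persists near $f$. By Lemma \ref{distortion}, we can choose $H$ in advance so that, for all systems near $f$, the fields
$$
V(z)=Df_v(z)\tr\xi\,/\,|Df_v(o)\tr\xi|
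$$
belong to $\mathcal V_H$ for all $v$ and all $\xi\neq0$. For these fields, \eqref{strict} gives \eqref{admissible}.
\end{proof}

\subsection{Proof of Lemma \ref{cancellation}}

We use a discrete case of Finner's inequality \cite{finner}. Suppose finitely many variables range over finite sets, each non-negative function $F_i$ is a function of some of them, and each variable is an argument of at least two of the functions. Then
\begin{equation}\label{finner}
\sum\prod_iF_i\leq\prod_i\|F_i\|_{\ell^2}.
\end{equation}
To prove it, sum over one variable at a time, using Cauchy--Schwarz and $\|\cdot\|_{\ell^\infty}\leq\|\cdot\|_{\ell^2}$.

\begin{proof}[Proof of Lemma \ref{cancellation}]
As in Section \ref{reduction}, we may assume that $f\in\cU_m$ for all values of the variables. Let $m$ also denote the product measure on $\Sigma=(\cA^L)^\NN$, and write $m(v)=m([v])$. Iterating \eqref{admissible} gives
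\begin{equation}\label{square}
\sum_{|v|=j}m(v)^2\,|Df_v(o)\tr\xi|^{-\beta}\leq|\xi|^{-\beta}\qquad\text{whenever }L\mid j.
\end{equation}
In particular, $m_*=\max_{u\in\cA^L}m(u)<1$.

We consider only lengths $n=\ell^2$ with $L\mid\ell$. If the windows at two given positions agree, the later one is determined by the letters before it. This has probability at most $m_*^{\ell/L-2}$. By Borel--Cantelli, there is a set $\Sigma_0$ of positive measure on which $x|n$ has no repeated positions for all such $n$ beyond a fixed length. Let $\mu$ be the image under $\pi_f$ of the restriction of $m$ to $\Sigma_0$.

Given a large $\xi$, take the least such $n$ with $\lambda^n\leq|\xi|^{-d-1}$. Then $n\approx\ln|\xi|$ and
$$
\widehat\mu(\xi)=Z+O(|\xi|^{-d}),\qquad Z=\sum_{x\in\cA^n}c(x)\,e(\xi\cdot f_x(o)).
$$
The coefficients $c(x)=m([x]\cap\Sigma_0)\leq m(x)$ are non-random, and they vanish on words with a repeated position. We claim that, for each $k$,
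\begin{equation}\label{Z moment}
\EE|Z|^{2k}\leq|\xi|^{-k\beta+o(1)}.
\end{equation}

\emph{Step 1: one tuple.} Expand $|Z|^{2k}$ as a sum over tuples $(x^1,\dots,x^{2k})$. Let $j_i$ be the least $j\in\{\ell,2\ell,\dots,n-\ell\}$ such that the window of $x^i$ at $j$ occurs nowhere in the other words. If there is none, put $j_i=n$. Write $x^i=v^iw^i$ with $|v^i|=j_i$.

For $j_i<n$, the variable attached to $(x^i,j_i)$ affects only the $i$th factor. The average over the translation parts of these variables therefore splits into a product. By \eqref{local}, its $i$th factor has the form
$$
\int e\big(\pm\xi\cdot f^\circ_v(b'+\eps_nt)\big)\chi(t)\,dt.
$$
Here $v=x^i|(j_i-1)$, the system $f^\circ$ is obtained by setting the attached variables to zero, and $\chi$ is the density of $t$.

Let $A=\eps_n|Df^\circ_v(o)\tr\xi|$. By Lemma \ref{distortion}, the gradient of the phase has size $\approx A$, and its higher derivatives are $O(A)$. Integrating by parts $d$ times bounds the integral by a constant times $\min(1,A^{-d})\leq A^{-\beta/2}$. The derivatives of $f_v$ and $f_v^\circ$ agree at $z_{j_i-1}(x^i)$. So Lemma \ref{distortion} also gives $A\approx\eps_n|Df_{v^i}(o)\tr\xi|$, whatever the values of the attached variables.

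For $j_i=n$ we have $|Df_{v^i}(o)\tr\xi|\leq1$, and the trivial bound suffices. Thus
$$
\Big|\EE\prod_ie(\pm\xi\cdot f_{x^i}(o))\Big|\lesssim\eps_n^{-k\beta}\,\EE\prod_i|Df_{v^i}(o)\tr\xi|^{-\beta/2}.
$$
Put $F(v)=m(v)|Df_v(o)\tr\xi|^{-\beta/2}$. Since $\eps_n^{-1}=|\xi|^{o(1)}$, we obtain
\begin{equation}\label{tuples}
\EE|Z|^{2k}\leq|\xi|^{o(1)}\,\EE\sum_{x^1,\dots,x^{2k}}\prod_iF(v^i)\,m(w^i).
\end{equation}

\emph{Step 2: the sum over tuples.} Fix $f$. To each tuple assign a \emph{pattern} that records the numbers $j_i$, the first $\ell$ letters of every word, and, for each $i$ and each $j\in\{\ell,\dots,j_i-\ell\}$ divisible by $\ell$, a place in another word where the window of $x^i$ at $j$ occurs. There are $e^{O(\sqrt n\ln n)}=|\xi|^{o(1)}$ patterns.

A pattern prescribes some letters and equates others. Every letter of $v^i$ is either prescribed or equated with a letter of a different word. We sum over all tuples that satisfy these constraints.

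First sum over those letters of $w^i$ that occur in no equation. This replaces $m(w^i)$ by a marginal $H_i$ with $\|H_i\|_{\ell^2}\leq\|H_i\|_{\ell^1}=1$. Regard each remaining class of equated letters as one variable, unless its value is prescribed. Each variable meets at least two words, so it is an argument of at least two of the functions $F(v^i)$, $H_i$. Prescribing or identifying arguments does not increase an $\ell^2$ norm. By \eqref{finner} and \eqref{square}, the pattern contributes at most $|\xi|^{-k\beta}$ to the sum in \eqref{tuples}. This proves \eqref{Z moment}.

\emph{Step 3: all frequencies.} For dyadic $R$, choose an $R^{-d}$-net of $O(R^{d^2+d})$ points in $\{R\leq|\xi|\leq2R\}$. Fix $\eps>0$ and take $k$ large in \eqref{Z moment}. By Markov's inequality and Borel--Cantelli, almost surely $|\widehat\mu(\xi)|\lesssim|\xi|^{-\beta/2+\eps}$ on all the nets. Since $\widehat\mu$ is Lipschitz, the same bound holds for all $|\xi|\geq1$. As $\eps$ is arbitrary, $\dim_FK_f\geq\beta$.
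\end{proof}

\section{Proof of Theorem \ref{thm sharp}}\label{proof sharp}

\subsection{The Systems and Their Hausdorff Dimension}

Choose $2<\theta<\min(\theta_0,3)$, and put $a=1/(10d)$ and $b=a^\theta$. Write vectors as $(t,y)\in\RR\times\RR^{d-1}$. Consider the systems within $C^3$ distance $\eta$ of the two maps
$$
(t,y)\mapsto(at\pm\tfrac12,\,by).
$$
For small $\eta$ they satisfy the inequality in the theorem. The constants below do not depend on $\eta$.

The difference of two points in different first-level pieces lies in the cone $|y|\leq|t|$. If the difference of two points lies in this cone, so does the difference of their images under either map, and $|t|$ is multiplied by at least $a-C\eta$. Hence sequences with exactly $n$ common initial letters have images $\gtrsim(a-C\eta)^n$ apart. The mass distribution principle gives
\begin{equation}\label{lower}
\dim_HK_f\geq\frac{\ln2}{-\ln(a-C\eta)}.
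\end{equation}

\subsection{The Fourier Dimension}

We claim that, for $|u|=n$, there are $v,k\in\RR^{d-1}$ with $|v|,|k|\leq1$ such that
$$
f_u(X)-f_u(0)\subseteq\{(t,y):|y-tv-t^2k|\leq w_n\},\qquad w_n\lesssim(b+C\eta)^n.
$$
For $n=0$, take $v=k=0$. Suppose the inclusion holds for $u$, and note that $f_u(X)$ has diameter at most $r_n\approx(a+C\eta)^n$. Apply one more map. By Taylor's theorem, the displacement $(t,tv+t^2k+h)$, with $|h|\leq w_n$, becomes
$$
t'=At+Bt^2+O(\eta w_n+r_n^3),\qquad y'=tV+t^2W+bh+O(\eta w_n+r_n^3),
$$
where $A=a+O(\eta)$, $B=O(\eta)$, $V=bv+O(\eta)$, and $W=bk+O(\eta)$. Put $v'=V/A$ and $k'=(W-Bv')/A^2$. Since $b<a^2$, we have $|v'|,|k'|\leq1$, and
$$
|y'-t'v'-t'^2k'|\leq(b+C\eta)w_n+Cr_n^3.
$$
Since $a^3<b$, this recursion proves the claim.

A parabola lies in a hyperplane when $d\geq3$. So $K_f$ is covered by $2^n$ slabs of width $2w_n$. Suppose a probability measure $\mu$ on $K_f$ satisfies $|\widehat\mu(\xi)|\lesssim|\xi|^{-\beta/2}$ with $0<\beta<2$. Majorizing an interval by a Fej\'er kernel shows that a slab of width $2w$ with unit normal $\mathbf n$ has measure
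$$
\lesssim w\int_{|r|\leq1/w}|\widehat\mu(r\mathbf n)|\,dr\lesssim w^{\beta/2}.
$$
Thus $1\lesssim2^n(b+C\eta)^{n\beta/2}$ for all $n$, and so
$$
\dim_FK_f\leq\frac{2\ln2}{-\ln(b+C\eta)}.
$$
Because $b<a^2$, this is smaller than the right side of \eqref{lower} when $\eta$ is small. This proves Theorem \ref{thm sharp}.

\end{document}
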